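\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\aperf}{\mathrm{APerf}}
\newcommand{\RG}{R\Gamma}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\lt}{\otimes^{L}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

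\begin{document}

\title[Descent along universal submersions]{Descent along universal submersions
and a direct summand theorem for singular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a noetherian local ring, or an excellent ring of finite dimension, we show
that complexes descend along a ring map if and only if the map is universally
submersive. No finiteness is required of the map. The main step bounds the index
of descent of all proper covers by the multiplicity, which extends the direct
summand theorems of Andr\'e and Bhatt to singular rings.
\end{abstract}

\maketitle

\section{Introduction}

Modules descend along a map of rings $R\to S$ exactly when the map is pure
\cite{Mes}. For the derived $\infty$-category $D(R)$, the corresponding problem is
to decide when the functor
\begin{equation}\label{descent}
D(R)\longrightarrow \Tot\bigl(D(S)\rightrightarrows D(S\lt_R S)\ \cdots\bigr)
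\end{equation}
is an equivalence. Many maps which are not pure have this property. The usual way
to verify it is through the following condition; see \cite[Sec.~3]{MGal} and
\cite[Sec.~11.2]{BS17}.

\begin{definition}[The index of descent]
Let $\eta\colon R\to C$ be a map in $D(R)$, with fiber $f\colon I\to R$. The
\emph{index} $\ind_R(C)$ is the least $n\geq 0$ for which the derived tensor power
$f^{\otimes n}\colon I^{\otimes n}\to R$ is zero, and is $\infty$ if there is no
such $n$. A ring map $R\to S$ is \emph{descendable} if $\ind_R(S)<\infty$.
\end{definition}

Thus the index is at most one exactly when $\eta$ splits. For a descendable map,
\eqref{descent} is an equivalence \cite[Prop.~3.22]{MGal}. Call $R\to S$
\emph{universally submersive} if $\spec S\to\spec R$ is a topological quotient map
after every base change. For noetherian $R$ these are the $v$-covers
\cite{Rydh}.

\begin{theorem}[{Bhatt--Scholze \cite[Prop.~11.25]{BS17}}]\label{BSthm}
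A universally submersive map of finite type between noetherian rings is
descendable.
\end{theorem}

Mathew \cite[Th.~5.5]{MRig} extends this to finitely presented $v$-covers of
arbitrary rings. The index obtained in these results depends on the cover, so they
do not pass to limits. This leaves open the question of which general maps
satisfy descent. Basic cases are the maps from a domain $R$ to its absolute
integral closure $R^+$, or to a product of valuation rings. Some hypothesis on $R$
is needed, since even faithfully flat maps can fail to be descendable
\cite{Aoki24, Zelich}.

Behind this lies a second question: for a fixed ring, is the index bounded
independently of the cover? For proper covers of regular rings the answer is given
by the direct summand theorem and its derived form.

\begin{theorem}[{Andr\'e \cite{And18}, Bhatt \cite{Bha12, Bha18}}]\label{dsc}
If $R$ is regular and $Y\to\spec R$ is proper and surjective, then
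$\ind_R \RG(Y,\sO_Y)\leq 1$.
\end{theorem}

This paper answers the second question for all noetherian local rings and all
excellent rings, and the first when the dimension is also finite. The bound is the
Hilbert--Samuel multiplicity $e(R)$, corrected for associated primes of smaller
dimension.

\begin{definition}[The degree]\label{degdef}
The (arithmetic) \emph{degree} of a finite module $N$ over a complete noetherian
local ring $R$ is
\[ \deg N=\sum_{\p\in\mathrm{Ass}(N)}
\mathrm{length}\,H^0_{\p}(N_\p)\cdot e(R/\p). \]
For any noetherian ring $R$, put $\delta(R)=\sup_\m \deg\widehat{R_\m}$, where $\m$
runs over the maximal ideals.
\end{definition}

If $R$ is local and $\widehat R$ is unmixed, then $\delta(R)=e(R)$. This applies to
Cohen--Macaulay local rings and to excellent local domains. The number
$\delta(R)$ is finite when $R$ is local or excellent (Lemma~\ref{finite}), and it
equals one when $R\neq0$ is regular.

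\begin{theorem}\label{proper}
Let $R$ be a noetherian ring. For every proper surjection $Y\to\spec R$,
\[ \ind_R\RG(Y,\sO_Y)\leq\delta(R). \]
\end{theorem}

For every value of the multiplicity, equality is attained by a plane curve
singularity (Example~\ref{sharp}). Since the bound is uniform, we can pass to
limits, and descent turns out to be a topological condition.

\begin{theorem}\label{main}
Let $R$ be a noetherian ring of dimension $d<\infty$ with $\delta(R)<\infty$; for
instance, $R$ may be any noetherian local ring or any excellent ring of finite
dimension. For an arbitrary ring map $R\to S$, the following are equivalent:
\begin{enumerate}
\item $R\to S$ is universally submersive.
\item $\ind_R(S)\leq (d+1)^2\,\delta(R)$.
\item $R\to S$ is descendable.
\item The functor \eqref{descent} is an equivalence.
\end{enumerate}
\end{theorem}

We do not claim that the factor $(d+1)^2$ is optimal, but some dependence on $d$ is
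necessary (Example~\ref{dimension}). Without the noetherian hypothesis, (1) does
not imply (4), even for integral extensions of normal domains
(Example~\ref{nonnoeth}). Two applications appear in Section~\ref{apps}. Almost
perfect complexes descend along all surjective maps of affinoid spaces over a
discretely valued field, flat or not. Also, the Rouquier dimension of an affine
variety over a perfect field is bounded in terms of its dimension and
multiplicities.

Descent along covers by regular schemes has been used to obtain uniform statements
by Aoki \cite{Aoki21} and by Ma--McDonald--R.G.--Schwede \cite{MMRS}. Invariants
close to the index are studied as measures of singularities in \cite{DLMV}. We
understand that the descendability of $R\to R_{\mathrm{perf}}$ for $F$-finite $R$
is known to experts, and we claim no novelty for that case.

To prove Theorem~\ref{proper} for a complete local domain, we construct a
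faithfully flat $R$-algebra which is filtered by $e(R)$ modules over rings in which
all proper covers split. In equal characteristic it is $R\otimes_A B$, where $A$ is
a Noether normalization of degree $e(R)$ and $B$ is a big Cohen--Macaulay algebra.
In mixed characteristic a Noether normalization over the Witt vectors can have much
larger degree. There we make $R$ finite over a hypersurface $W(k)[[X]]/(F)$ and
factor $F$ into distinguished elements in a larger ring of Witt vectors. The model
for this step is the factorization of primitive elements over an algebraically
closed perfectoid field, due to Fargues--Fontaine \cite[Ch.~2]{FF}. The argument
uses the theorems of Hochster--Huneke and Bhatt on $R^+$, so it is not a new proof
of Theorem~\ref{dsc}.

\subsection*{Conventions}
Rings are commutative and complexes are indexed cohomologically. Fibers, colimits
and tensor powers in $D(R)$ are derived. A finite sequence is \emph{Koszul-regular}
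on a ring if its Koszul complex is concentrated in degree zero. We use two standard
facts about this notion.
\begin{enumerate}
\item[(K1)] Koszul-regularity depends only on the length of the sequence and the
radical of the ideal it generates \cite[Sec.~2]{HM}.
\item[(K2)] Let $x$ be a system of parameters of a noetherian local ring $A$, and
let $B$ be an $A$-algebra on which $x$ is Koszul-regular, with $B/xB\neq0$. Then
the derived and classical $x$-adic completions of $B$ agree and form a (balanced)
big Cohen--Macaulay algebra \cite[Sec.~8.5]{BH}. If $A$ is regular, such an algebra
is faithfully flat \cite[6.7]{HH}.
\end{enumerate}
Perfectoid rings are understood in the integral sense of \cite[Sec.~3]{BMS}.

\section{The index of descent}

\subsection{Generalities}
Fix a ring $R$. By a \emph{unital complex} we mean an object $C\in D(R)$ with a map
$R\to C$. We write $f\colon I\to R$ for the fiber of this map.

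\begin{definition}[The index on a complex]
For $M\in D(R)$, let $\iota_C(M)\in\mathbb N\cup\{\infty\}$ be the least $n$ such
that $f^{\otimes n}\otimes M\colon I^{\otimes n}\lt M\to M$ is zero. Thus
$\iota_C(R)=\ind_R(C)$.
\end{definition}

The next lemma is a numerical form of standard facts from \cite[Sec.~3]{MGal}.

\begin{lemma}\label{formal}
Let $C,C'$ be unital complexes.
\begin{enumerate}
\item If $R\to C'$ factors through $R\to C$, then $\iota_C\leq\iota_{C'}$.
\item The function $\iota_C$ does not increase under shifts, retracts, or tensoring
with an object of $D(R)$. For a triangle $M'\to M\to M''$ we have
$\iota_C(M)\leq\iota_C(M')+\iota_C(M'')$.
\item Let $B$ be an $R$-algebra. Then $\iota_C(B)=\ind_B(B\lt_R C)$, and this is the
least $n$ for which $I^{\otimes n}\to R\to B$ is zero. For $N\in D(B)$ we have
$\iota_C(N)\leq\iota_C(B)$.
\item If $\ind_R(C')\leq m$ and $\iota_C(C')\leq n$, then $\ind_R(C)\leq mn$.
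\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $f$ factors through the fiber of $R\to C'$. In (2) only the last claim needs
proof. Let $a=\iota_C(M')$ and $b=\iota_C(M'')$ be finite. The map
$f^{\otimes b}\otimes M$ becomes zero in $M''$, so it lifts to
$g\colon I^{\otimes b}\lt M\to M'$. Then $f^{\otimes(a+b)}\otimes M$ factors through
$f^{\otimes a}\otimes g$, which factors through $f^{\otimes a}\otimes M'=0$.

For (3), if $f^{\otimes n}\otimes B$ is zero in $D(R)$, then so is
$I^{\otimes n}\to B$. If the latter is zero, then $f^{\otimes n}\otimes B$ is zero
in $D(B)$ by adjunction, and hence in $D(R)$. The last claim holds because $N$ is a
retract of $B\lt_R N$.

For (4), let $f'\colon I'\to R$ be the fiber for $C'$. As $f'^{\otimes m}=0$, the
object $R$ is a retract of the cone of $f'^{\otimes m}$. This cone is an iterated
extension of the objects $C'\lt I'^{\otimes j}$ for $0\leq j<m$, so (2) applies.
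\end{proof}

In particular, if $R\to B$ factors through $C$, then $\iota_C(N)\leq1$ for all
$N\in D(B)$.

\subsection{Passage to complete local rings}

\begin{lemma}\label{complete}
Let $R$ be a complete noetherian local ring, and let $E$ be the injective hull of
its residue field.
\begin{enumerate}
\item We have $\ind_R(C)\leq n$ if and only if $H^0(I^{\otimes n}\lt E)\to E$ is
zero.
\item A filtered colimit of $R$-algebras of index $\leq n$ has index $\leq n$.
\item If $B$ is a faithfully flat $R$-algebra, then $\ind_R(C)=\iota_C(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Matlis duality gives $R=R\Hom(E,E)$, so
$\Hom_{D(R)}(M,R)=\Hom_R(H^0(M\lt E),E)$ for all $M$. This proves (1), and (2)
follows because $H^0(I^{\otimes n}\lt E)$ commutes with filtered colimits. For (3),
suppose that $I^{\otimes n}\to B$ is zero. Then so is
$H^0(I^{\otimes n}\lt E)\to E\to E\otimes B$, and the second arrow is injective.
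Thus $\ind_R(C)\leq\iota_C(B)$. The other inequality is Lemma~\ref{formal}(2).
\end{proof}

\begin{lemma}\label{localglobal}
Let $R$ be noetherian, and suppose that $\iota_C(\widehat{R_\m})\leq n$ for all
maximal ideals $\m$.
\begin{enumerate}
\item If $C\in D^b_{\mathrm{coh}}(R)$, then $\ind_R(C)\leq n$.
\item If $\dim R=d<\infty$, then $\ind_R(C)\leq(d+1)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $I^{\otimes n}$ is pseudocoherent, so $\Hom_{D(R)}(I^{\otimes n},R)$
commutes with flat base change. Its element $f^{\otimes n}$ vanishes over every
$\widehat{R_\m}$, and is therefore zero.

For (2), let $P=\prod_\m\widehat{R_\m}$. Lemma~\ref{formal}(3) gives
$\iota_C(P)\leq n$. The algebra $P$ is faithfully flat, so $P/R$ is flat. The fiber
of $R\to P$ is $(P/R)[-1]$, and the $(d+1)$st tensor power of its map to $R$ lies
in $\Ext^{d+1}_R((P/R)^{\otimes(d+1)},R)$. This group is zero, because flat
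$R$-modules have projective dimension at most $d$ \cite[II.3.2.7]{RG}. Hence
$\ind_R(P)\leq d+1$, and Lemma~\ref{formal}(4) finishes the proof.
\end{proof}

\subsection{Passage to domains}

\begin{lemma}\label{devissage}
Let $R$ be a complete noetherian local ring. If
$\iota_C(R/\p)\leq c\cdot e(R/\p)$ for all primes $\p$, then
$\ind_R(C)\leq c\deg R$.
\end{lemma}

\begin{proof}
We show that $\iota_C(N)\leq c\deg N$ for finite modules $N$, by induction on the
number of associated primes. Let $\p$ be maximal in $\mathrm{Ass}(N)$, and put
$N'=H^0_\p(N)$. Then $\mathrm{Ass}(N')=\{\p\}$, so $N'$ embeds in $N'_\p$, a module
of finite length $\ell$ over $R_\p$. Intersecting $N'$ with a composition series of
$N'_\p$ filters it by $\ell$ modules over $R/\p$. Hence
$\iota_C(N')\leq c\,\ell\, e(R/\p)$. The associated primes of $N/N'$ are the other
associated primes of $N$, and $N'$ vanishes at each of them. Thus
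$\deg N=\ell\,e(R/\p)+\deg(N/N')$, and the induction goes through.
\end{proof}

\begin{lemma}\label{finite}
If $R$ is excellent, then $\delta(R)<\infty$.
\end{lemma}

\begin{proof}
The degree is subadditive in short exact sequences, since $H^0_\p$ is left exact.
By taking a prime filtration we may assume that $R$ is a domain. Its completed local
rings are then reduced and equidimensional, so $\deg\widehat{R_\m}=e(R_\m)$. For
each prime $\q$, there is a nonempty regular open subset of $V(\q)$ along which
$\spec R$ is normally flat. The multiplicity of $\spec R$ is constant on this subset
\cite{Bennett}. By noetherian induction it takes finitely many values.
\end{proof}

\section{Absorbing algebras}

This section provides flat algebras over regular rings in which all proper covers
split.

\begin{definition}[Absorbing algebras]
An algebra $B$ over a noetherian ring $R$ is \emph{absorbing} if, for every proper
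surjection $Y\to\spec R$, the map $R\to B$ factors through $R\to\RG(Y,\sO_Y)$ in
$D(R)$.
\end{definition}

Any algebra over an absorbing algebra is absorbing.

\subsection{Positive residue characteristic}
Fix a prime $p$. For a domain $R$, let $\widehat{R^+}$ be the $p$-adic completion of
$R^+$. It agrees with the derived completion, and it equals $R^+$ in characteristic
$p$.

\begin{theorem}[{Hochster--Huneke \cite{HH}, Bhatt \cite{Bha12, Bha20}}]\label{plus}
Let $R$ be an excellent domain.
\begin{enumerate}
\item If $R$ is local of characteristic $p$, or complete local of mixed
characteristic $(0,p)$, then $\widehat{R^+}$ is a perfectoid big Cohen--Macaulay
$R$-algebra.
\item Let $Y\to\spec R$ be an alteration, and let $Y^+$ be the absolute integral
closure of $Y$. Then $R^+\to\RG(Y^+,\sO)$ is an isomorphism after derived
$p$-completion.
\end{enumerate}
\end{theorem}

Part (2) is the colimit over finite covers of the theorems on killing coherent
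cohomology in \cite[Th.~1.5]{Bha12} and \cite[Sec.~3]{Bha20}. The mixed
characteristic case is due to Bhatt--Lurie.

\begin{corollary}\label{plusabsorbs}
For an excellent domain $R$, the algebra $\widehat{R^+}$ is absorbing.
\end{corollary}

\begin{proof}
A proper surjection $Y\to\spec R$ has a closed subscheme $Y_1$ which is an
alteration of $\spec R$. Use the map
$\RG(Y,\sO)\to\RG(Y_1^+,\sO)^\wedge_p\simeq\widehat{R^+}$.
\end{proof}

\subsection{Characteristic zero}
Here we reduce modulo $p$, as in the constructions of big Cohen--Macaulay algebras
by Hochster--Huneke \cite{HH} and Schoutens \cite{Schoutens}.

\begin{proposition}\label{equichar}
Let $A=k[[X_1,\dots,X_d]]$ for a field $k$. There is an $A^+$-algebra $B$ which is
faithfully flat over $A$ and absorbing over every finite $A$-subalgebra
$R\subset A^+$.
\end{proposition}

\begin{proof}
In characteristic $p$ take $B=A^+$. Now let $k$ have characteristic zero, and let
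$\Lambda$ be the directed set of finitely generated $\Z[X]$-subalgebras of $A^+$.

We claim that each $T\in\Lambda$ has a $\Z[X]$-algebra map to a ring $D_T^+$, where
$D_T$ is an excellent regular local ring of positive characteristic in which $X$ is
part of a regular system of parameters. Choose a finite $A$-subalgebra
$R\subset A^+$ containing $T$. The map $\Z[X]\to A$ is regular, so by Popescu's
theorem \cite[Tag 07GC]{Stacks}, $A$ is a filtered colimit of smooth
$\Z[X]$-algebras $A_j$. For large $j$, the algebra $R$ comes from a finite
$A_j$-algebra $R_j$ such that $\spec R_j\to\spec A_j$ is surjective and $T\to R$
factors through $R_j$. As $A_j/(X)$ maps to $k$, some maximal ideal $\mathfrak n$ of
$A_j$ contains $X$. Its residue characteristic is a prime $p$. Put
$D_T=(A_j/p)_{\mathfrak n}$. By surjectivity there is an $A_j$-algebra map from
$R_j$ to an algebraic closure of $\Frac D_T$. It lands in $D_T^+$, which proves the
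claim.

Set
\[ B_0=\varinjlim_{T\in\Lambda}\ \prod_{T'\supset T}D_{T'}^+ . \]
The chosen maps make $B_0$ an algebra over $A^+=\varinjlim T$. By
Theorem~\ref{plus}(1), $X$ is a regular sequence on $B_0$ and $B_0/XB_0\neq0$. The
$X$-adic completion $B$ of $B_0$ is therefore faithfully flat over $A$, by (K2).

It remains to show that $B_0$ is absorbing over each finite $R\subset A^+$. Let
$Y\to\spec R$ be a proper surjection. For all large $T\in\Lambda$ contained in $R$,
it has compatible proper surjective models $Y_T\to\spec T$. Let $I$ and $I_T$ be the
fibers of $R\to\RG(Y,\sO)$ and $T\to\RG(Y_T,\sO)$. Then
$I=\varinjlim I_T\lt_T R$.

For $T'\supset T$, the image of $T$ in $D_{T'}^+$ lies in a finite extension of
$D_{T'}$. Applying Corollary~\ref{plusabsorbs} to the base change of $Y_T$ to this
extension, we see that $I_T\to D_{T'}^+$ is zero in $D(T)$. Taking the product over
$T'$ shows that $I_T\lt_T R\to B_0$ is zero. Finally, $I$ is pseudocoherent, so
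there is a perfect complex $P$ with a map $P\to I$ whose cone lies in negative
degrees. The map $P\to I$ factors through some $I_T\lt_T R$, and
$\Hom(I,B_0)\to\Hom(P,B_0)$ is injective. Hence $I\to B_0$ is zero.
\end{proof}

\section{Factoring primitive elements}

In this section $k$ is a perfect field of characteristic $p$, and
$X=(X_1,\dots,X_d)$. Our goal is the following replacement for
Proposition~\ref{equichar}.

\begin{proposition}\label{mixed}
Let $A=W(k)[[X]]/(F)$ be a domain of characteristic zero, where $F(0)$ has $p$-adic
valuation $s$ with $1\leq s<\infty$. There are a faithfully flat $A$-algebra $B$ and
elements $\xi_1,\dots,\xi_s\in B$ such that $\xi_1\cdots\xi_s=0$ and each map
$A\to B/\xi_i$ extends to $\widehat{A^+}$.
\end{proposition}

\subsection{Review of perfectoid rings}
Let $C$ be a perfect $\mathbb F_p$-algebra which is $\alpha$-adically complete. Then
$W(C)/(p-[\alpha])$ is perfectoid with tilt $C$. Any perfectoid algebra $P$ over it
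has the form $W(P^\flat)/(p-[\alpha])$. Here $p-[\alpha]$ is a nonzerodivisor, and
$W(P^\flat)$ is $(p,[\alpha])$-adically complete \cite[Sec.~3]{BMS}. We also need the
following results.

\begin{theorem}\label{perfd}
Let $P$ be a perfectoid ring.
\begin{enumerate}
\item \textup{(Andr\'e's flatness lemma \cite[Th.~7.14]{BS22}.)} There is a
$p$-completely faithfully flat perfectoid $P$-algebra in which every element has a
compatible system of $p$-power roots.
\item \textup{(\cite[Sec.~2.1.3, Prop.~2.1.11]{CS}.)} The ring $P$ is reduced. If
$g\in P$ has compatible $p$-power roots, then the $p$-adic completion of
$P/(g^{1/p^\infty})$ is perfectoid. If $g_1,\dots,g_n$ have such roots, then the
$(p,g_1,\dots,g_n)$-adic completion of $P$ is perfectoid.
\item \textup{(\cite{And20}, \cite[Lem.~4.5]{MS}.)} Over a complete noetherian local
domain $A$ of mixed characteristic, any two perfectoid big Cohen--Macaulay algebras
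have $A$-algebra maps to a third one.
\end{enumerate}
\end{theorem}

\subsection{Primitive elements}
Let $C$ be a perfect $k[X]$-algebra with $X$ in its Jacobson radical. Put
$J=\sqrt{XC}$. This ideal is generated by the $p$-power roots of the $X_i$. We write
$[X]$ for the sequence of Teichm\"uller lifts $[X_i]\in W(C)$.

\begin{definition}[Primitive elements, after \cite{FF}]
An element $G=\sum_i[g_i]p^i\in W(C)$ is \emph{primitive of degree $t$} if
$g_0,\dots,g_{t-1}\in J$ and $g_t$ is a unit. Equivalently, for every prime
$\q\supset J$, the image of $G$ in the discrete valuation ring $W(\kappa(\q))$ has
valuation $t$.
\end{definition}

This property is preserved by maps of such algebras $C$. Primitive elements of
degree zero are units.

\begin{lemma}\label{primitive}
Let $G$ be primitive of degree $t\geq1$.
\begin{enumerate}
\item The ideals $(G,[X])$ and $(p,[X])$ of $W(C)$ have the same radical.
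\item Suppose that $G=(p-[\alpha])G'$ with $\alpha$ in the Jacobson radical of $C$.
Then $p-[\alpha]$ is primitive of degree $1$, and $G'$ is primitive of degree $t-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak j\subset W(C)$ be generated by all $[X_i^{1/p^n}]$. The surjection
$W(C)/(p^{t+1},\mathfrak j)\to W_{t+1}(C/J)$ is an isomorphism modulo $p$, and its
target is flat over $\Z/p^{t+1}$. It is therefore an isomorphism, so
$[g_i]\in(p^{t+1},\mathfrak j)$ for $i<t$. Thus $G$ is congruent modulo
$\mathfrak j$ to $p^t$ times a unit. This gives (1).

For (2), write $v_\q$ for the valuation at a prime $\q\supset J$. If $\q$ is maximal,
then $v_\q(p-[\alpha])=1$, so $v_\q(G')=t-1$. Hence the Teichm\"uller coefficient of
$p^{t-1}$ in $G'$ is a unit of $C$. For every $\q\supset J$ we then have
$v_\q(G')\leq t-1$ and $v_\q(p-[\alpha])\leq1$. The sum of these is $t$, so both are
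equalities.
\end{proof}

\subsection{The factorization}
Call a perfect $k[X]$-algebra $C$ \emph{good} if it is nonzero and derived
$X$-complete, and $X$ is Koszul-regular on it. Then $X$ lies in the Jacobson radical
of $C$. The sequence $(p,[X])$ is Koszul-regular on $W(C)$, and $W(C)$ is derived
complete, hence classically complete, along it. So $X_i\mapsto[X_i]$ defines a map
$W(k)[[X]]\to W(C)$, natural in $C$. This map is faithfully flat by (K2). The image
of $F$ is primitive of degree $s$, because $F-F(0)$ maps to zero in $W(C/J)$.

\begin{lemma}\label{step}
Let $C$ be good, and let $G\in W(C)$ be a divisor of $F$ which is primitive of
degree $t\geq1$. There are a map of good $k[X]$-algebras $C\to C'$ and a
factorization $G=\xi G'$ in $W(C')$ such that $G'$ is primitive of degree $t-1$ and
$A\to W(C')/\xi$ extends to $\widehat{A^+}$.
\end{lemma}

\begin{proof}
Let $C_1$ be the $\alpha$-adic completion of $C[\alpha^{1/p^\infty}]$, for a new
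variable $\alpha$, and put $P_1=W(C_1)/(p-[\alpha])$. This is a $p$-torsion-free
perfectoid $W(C)$-algebra, and $P_1/p=C_1/\alpha$ is a nonzero free $C$-module.
Choose $P_1\to P_2$ as in Theorem~\ref{perfd}(1). Write $x$ and $g$ for the images
of $[X]$ and $G$ in $P_2$. The sequence $(p,x)$ is Koszul-regular on $P_2$ and
generates a proper ideal. By Lemma~\ref{primitive}(1) and (K1), the same holds for
$(g^{1/p^n},x)$, for every $n$.

Let $P_3=P_2/(g^{1/p^\infty})$. Consider the complexes
$[P_2\xrightarrow{g^{1/p^n}}P_2]$ in degrees $-1$ and $0$. They form a direct system
whose transition maps are $g^{(p-1)/p^{n+1}}$ in degree $-1$ and the identity in
degree $0$. The transition maps vanish on $H^{-1}$, because $P_2$ is reduced. The
colimit is therefore $P_3$. It follows that $x$ is Koszul-regular on $P_3$ and that
$P_3/xP_3\neq0$. Moreover $p$ is nilpotent modulo $x$, and $P_3$ is an $A$-algebra
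since $G$ divides $F$.

As $X$ is a system of parameters of $A$, the $x$-adic completion of $P_3$ is a
perfectoid big Cohen--Macaulay $A$-algebra, by (K2) and Theorem~\ref{perfd}(2). By
Theorems~\ref{plus}(1) and~\ref{perfd}(3), this completion and $\widehat{A^+}$ both
map to a perfectoid big Cohen--Macaulay $A$-algebra $P$. After completing once more,
we may assume that $P$ is $x$-adically complete.

Put $C'=P^\flat$ and $\xi=p-[\alpha]$. We have maps $C\to C_1\to C'$ and an
isomorphism of $W(C)$-algebras $P=W(C')/\xi$. As $G$ vanishes in $P$, we can write
$G=\xi G'$. Each $W(C')/\xi^n$ is an iterated extension of copies of $P$, so it is
derived $[X]$-complete. Hence so are the limit $W(C')$ and its quotient $C'$. In
particular $X$ lies in the Jacobson radical of $C'$, as does $\alpha$. By
Lemma~\ref{primitive}(2), $\xi$ and $G'$ are primitive of degrees $1$ and $t-1$.
Finally, $(\xi,[X])$ is a regular sequence on $W(C')$. By Lemma~\ref{primitive}(1)
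and (K1), the sequence $(p,[X])$ is Koszul-regular. So $X$ is Koszul-regular on
$C'$, and $C'$ is good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mixed}]
The $X$-adic completion of $k[X^{1/p^\infty}]$ is good. Start with this ring and
$G=F$, and apply Lemma~\ref{step} $s$ times. We obtain a good algebra $C$ and a
factorization $F=u\,\xi_1\cdots\xi_s$ in $W(C)$, with $u$ a unit. Each $W(C)/\xi_i$
is an algebra over the quotient constructed at the $i$th step, and hence over
$\widehat{A^+}$. Take $B=W(C)/F$. It is faithfully flat over $A$ by base change.
\end{proof}

\section{The proper case}

We now combine the preceding two sections.

\begin{proposition}\label{key}
Let $R$ be a complete noetherian local domain with algebraically closed residue
field $k$, and let $e=e(R)$. There are a faithfully flat $R$-algebra $M$ and ideals
$\fa_1,\dots,\fa_e\subset M$ such that $\fa_1\cdots\fa_e=0$ and each $M/\fa_i$ is an
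absorbing $R$-algebra.
\end{proposition}

\begin{proof}
Choose a system of parameters $x_1,\dots,x_d$ which generates a reduction of the
maximal ideal. Let $A\subset R$ be the image of $k[[X]]$ in equal characteristic, or
of $W(k)[[X]]$ in mixed characteristic, under $X_i\mapsto x_i$. Then $R$ is finite
over $A$. Put $K=\Frac A$, $L=\Frac R$ and $r=[L:K]$.

In equal characteristic $A=k[[X]]$, and we put $s=1$. In mixed characteristic
$A=W(k)[[X]]/(F)$ for dimension reasons, and we let $s$ be the length of
$A/XA=W(k)/F(0)$. This length is finite because $R/xR$ is artinian. In both cases
\[ e=e((x);R)=r\cdot e((X);A)=rs. \]
Propositions~\ref{equichar} and~\ref{mixed}, with Corollary~\ref{plusabsorbs}, give a
faithfully flat $A$-algebra $B$ and elements $\xi_1,\dots,\xi_s\in B$ with product
zero, such that each $B_i=B/\xi_i$ is an $A^+$-algebra which is absorbing over all
finite $A$-subalgebras of $A^+$. In equal characteristic we take $\xi_1=0$.

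Set $M=R\otimes_AB$, which is faithfully flat over $R$. Let $\overline K=\Frac A^+$.
The artinian ring $L\otimes_K\overline K$ has length $r$. So there are $K$-embeddings
$\sigma_1,\dots,\sigma_r\colon L\to\overline K$, repeated if $L/K$ is inseparable,
such that the kernels $\mathfrak n_j$ of the induced maps
$L\otimes_K\overline K\to\overline K$ have product zero. Each $\sigma_j$ carries $R$
into $A^+$, and so defines a surjection
\[ M\to B_i,\qquad a\otimes b\mapsto\sigma_j(a)b. \]
Let $\fa_{ij}$ be its kernel. The $rs$ quotients $M/\fa_{ij}$ are absorbing over $R$.

It remains to compute the product of these ideals. Write $M_K=M\otimes_AK$. Then
\[ M_K/\xi_iM_K=(L\otimes_K\overline K)\otimes_{\overline K}(B_i\otimes_AK), \]
and the image of $\fa_{ij}$ in this ring lies in the ideal generated by
$\mathfrak n_j$. Hence $\prod_j\fa_{ij}$ maps into $\xi_iM_K$, and
$\prod_{i,j}\fa_{ij}$ maps to zero in $M_K$. Since $M$ is flat over the domain $R$,
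the map $M\to M_K$ is injective. Thus $\prod_{i,j}\fa_{ij}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper}]
Put $C=\RG(Y,\sO_Y)$. For an $R$-algebra $R'$, let $Y_{R'}$ be the ordinary base
change. There is a map $C\lt_RR'\to\RG(Y_{R'},\sO)$ under $R'$, so
Lemma~\ref{formal} gives
\begin{equation}\label{bc}
\iota_C(R')\leq\ind_{R'}\RG(Y_{R'},\sO).
\end{equation}

First let $R$ be as in Proposition~\ref{key}. The ideals $\fa_1\cdots\fa_i$ filter
$M$ in $e(R)$ steps, and each graded piece is a module over an absorbing algebra.
Thus $\iota_C(M)\leq e(R)$ by Lemma~\ref{formal}, and $\ind_R(C)\leq e(R)$ by
Lemma~\ref{complete}(3). By \eqref{bc} and Lemma~\ref{devissage}, the theorem follows
for all complete local rings with algebraically closed residue field.

Next let $R$ be any complete local domain. Write $R=Q/\p$ with $(Q,\mathfrak n)$
complete and regular. Choose a flat local map from $Q$ to a complete noetherian local
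ring $Q'$ with maximal ideal $\mathfrak nQ'$ and algebraically closed residue field.
Then $Q'$ is regular. The ring $R'=Q'/\p Q'$ is faithfully flat over $R$, and
$e(R')=e(R)$. The module $R$ embeds in $Q/(y)$, where $y$ is a maximal regular
sequence in $\p$. So $R'$ embeds in the Cohen--Macaulay module $Q'/(y)$, and is
unmixed. Hence $\deg R'=e(R)$. By Lemma~\ref{complete}(3), \eqref{bc} and the previous
case, $\ind_R(C)\leq e(R)$.

Applying \eqref{bc} and Lemma~\ref{devissage} again proves the theorem for all
complete local rings. Lemma~\ref{localglobal}(1) gives the general case.
\end{proof}

\section{Universal submersions}

To pass from proper covers to general ones, we need to control open covers.

\begin{lemma}\label{zariski}
Let $S$ be an $R$-algebra, and let $Y$ be a separated noetherian $R$-scheme of
dimension at most $d$. Suppose that $Y$ has a finite affine open cover $\{U_i\}$ such
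that each $U_i\to\spec R$ factors through $\spec S$. Then
$\iota_S(\RG(Y,\sO_Y))\leq d+1$.
\end{lemma}

\begin{proof}
Let $P_\bullet\to\Z$ be the \v Cech resolution of the constant sheaf on $Y$. Thus
$P_n$ is the sum of the extensions by zero of $\Z$ from the $(n+1)$-fold
intersections of the $U_i$. Let $P'=[P_d\to\dots\to P_0]$. The fiber of $P'\to\Z$ is
$\mathcal K[d]$ for a sheaf $\mathcal K$. By Grothendieck's vanishing theorem,
$H^{d+1}(Y,\mathcal K)=0$. So $\Z$ is a retract of $P'$ in the derived category of
abelian sheaves.

Now apply $R\Hom(-,\sO_Y)$. We find that $\RG(Y,\sO_Y)$ is a retract, in $D(R)$, of
the complex formed by the first $d+1$ terms of the \v Cech complex of $\sO_Y$. Each
of these terms admits an $S$-module structure extending its $R$-module structure.
Lemma~\ref{formal} gives the bound.
\end{proof}

\begin{proposition}\label{completecase}
Let $R$ be a complete noetherian local ring of dimension at most $d$. If $R\to S$ is
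universally submersive, then $\ind_R(S)\leq(d+1)\deg R$.
\end{proposition}

\begin{proof}
We have $\iota_S(R/\p)\leq\ind_{R/\p}(S/\p S)$, so by Lemma~\ref{devissage} we may
assume that $R$ is a domain. Every $R$-subalgebra of $S$ is universally submersive
over $R$. By Lemma~\ref{complete}(2), we may therefore assume that $S$ is of finite
type.

By the structure theorem for $h$-covers (\cite[Th.~3.1.9]{Voe},
\cite[Th.~3.12]{Rydh}), there is a proper surjection $Y\to\spec R$ which factors
through $\spec S$ Zariski locally on $Y$. After replacing $Y$ by a closed subscheme,
we may assume that it is an alteration, so that $\dim Y\leq d$. For
$C'=\RG(Y,\sO_Y)$, Theorem~\ref{proper} gives $\ind_R(C')\leq e(R)$, and
Lemma~\ref{zariski} gives $\iota_S(C')\leq d+1$. Now apply Lemma~\ref{formal}(4).
\end{proof}

We also use the valuative criterion \cite[Th.~2.8]{Rydh}. For noetherian $R$, it says
that $R\to S$ is universally submersive if and only if every map $R\to V$ to a
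discrete valuation ring \emph{lifts to $S$}, meaning that $R\to V\to V'$ factors
through $S$ for some valuation ring $V'$ dominating $V$.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1). Proposition~\ref{completecase} gives
$\iota_S(\widehat{R_\m})\leq(d+1)\delta(R)$ for all $\m$, and
Lemma~\ref{localglobal}(2) gives (2). Clearly (2) implies (3), and (3) implies (4) by
\cite[Prop.~3.22]{MGal}.

Assume (4). Let $R\to V$ be a map to a discrete valuation ring with uniformizer $t$.
Put $S_V=S\lt_RV$, and let $S_V^\bullet$ be its derived \v Cech nerve over $V$. Full
faithfulness of \eqref{descent} gives
\[ V\simeq\Tot(S_V^\bullet),\qquad V[1/t]\simeq\Tot(S_V^\bullet[1/t]). \]
Let $\overline S$ be the quotient of $H^0(S_V)$ by its $t$-power torsion. If $t$ is
not a unit in $\overline S$, then $\overline S$ is faithfully flat over $V$, and
$R\to V$ lifts to $S$.

Suppose instead that $t$ is a unit in $\overline S$. Then $t^n(1-ta)=0$ in $H^0(S_V)$
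for some $a$ and some $n\geq1$. The element $(ta)^n$ is idempotent. It gives a
decomposition $S_V=S'\times S''$, with $t$ invertible in $S'$ and nilpotent in
$H^0(S'')$. As $S'\lt_VS''=0$, we obtain
$V\simeq\Tot(S'^\bullet)\times\Tot(S''^\bullet)$. The element $t$ is invertible on
the first factor, so that factor is zero. Since $S'$ is an algebra over it, $S'=0$.
But then $S_V[1/t]=0$, which contradicts the formula for $V[1/t]$. This proves (1).
\end{proof}

\section{Applications and examples}\label{apps}

\subsection{Integral extensions and generic fibers}

\begin{corollary}\label{integral}
Let $R$ be a complete noetherian local domain. Every integral extension of $R$, and
in particular $R^+$, has index at most $e(R)$. In residue characteristic $p$, so does
the perfectoid ring $\widehat{R^+}$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{proper} with Lemma~\ref{complete}(2). The last claim follows
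from Lemma~\ref{complete}(1): since $E$ is $p$-power torsion, $I^{\otimes n}\lt E$ is
unchanged when $R^+$ is replaced by its $p$-completion.
\end{proof}

Write $\aperf$ for the $\infty$-category of almost perfect modules. For $t\in R$,
Mathew \cite[Th.~5.8]{MRig} shows that $R'\mapsto\aperf(\widehat{R'}[1/t])$ satisfies
descent along descendable maps of connective $E_\infty$-algebras over $R$. Here the
hat denotes derived $t$-completion.

\begin{corollary}\label{rigid}
Let $R$ be as in Theorem~\ref{main}, let $t\in R$, and let $S$ be an $R$-algebra with
derived \v Cech nerve $S^\bullet$. Suppose that every map from $R$ to a discrete
valuation ring which sends $t$ to a nonzero nonunit lifts to $S$. Then
\[ \aperf(\widehat R[1/t])\simeq\Tot\aperf(\widehat{S^\bullet}[1/t]). \]
\end{corollary}

\begin{proof}
The map $R\to S\times R/t\times R[1/t]$ satisfies the valuative criterion, so it is
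descendable. Any factor of its \v Cech nerve which involves $R/t$ or $R[1/t]$
vanishes after completing and inverting $t$. The theorem just quoted gives the
result.
\end{proof}

For example, take a map of affinoid algebras over a discretely valued field which is
surjective on Berkovich spectra. The corollary applies to the induced map of
topologically finitely generated rings of definition, with $t$ a uniformizer. The
derived structure on the \v Cech nerve must be kept when the map is not flat.

\subsection{Rouquier dimension}

\begin{corollary}
Let $R$ be a $d$-dimensional algebra of finite type over a perfect field. Then the
Rouquier dimension of $D^b_{\mathrm{coh}}(R)$ is less than $(2d+1)\,\delta(R)$.
\end{corollary}

\begin{proof}
By \cite{dJ} there is a projective surjection $\pi\colon Y\to\spec R$ with $Y$ smooth
of dimension $d$. The category $D^b_{\mathrm{coh}}(Y)$ has Rouquier dimension at most
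$2d$ \cite[Prop.~7.9]{Rou}. Put $n=\delta(R)$. It suffices to show that each
$N\in D^b_{\mathrm{coh}}(R)$ is a retract of an iterated extension of $n$ objects of
$R\pi_*D^b_{\mathrm{coh}}(Y)$.

Fix an integer $a$. Put $N_0=N$, and let $N_{j+1}$ be the fiber of
$N_j\to R\pi_*\tau^{\geq-a}L\pi^*N_j$. Let $I$ be the fiber of $R\to\RG(Y,\sO_Y)$. By
the projection formula there are maps $I^{\otimes j}\lt N\to N_j$ over $N$. Since
$R\pi_*$ has finite cohomological dimension, their cones lie in degrees
$\leq c_j-a$, for constants $c_j$ independent of $a$. So for $a\gg0$ the map
$\Hom(N_n,N)\to\Hom(I^{\otimes n}\lt N,N)$ is injective. Theorem~\ref{proper} then
shows that $N_n\to N$ is zero. Thus $N$ is a retract of the cone of this map, which
has the required form.
\end{proof}

\subsection{Examples}

\begin{example}[The multiplicity is attained]\label{sharp}
Suppose that $\ind_R(S)\leq n$, and let $\mathfrak b\subset R$ be an ideal. The image
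of $H^0(I\lt R/\mathfrak b)\to R/\mathfrak b$ is the kernel of
$R/\mathfrak b\to S/\mathfrak bS$. Hence $(\mathfrak bS\cap R)^n\subset\mathfrak b$.
Now take $R=k[[t^e,t^{e+1}]]$, $S=k[[t]]$ and $\mathfrak b=(t^e)$. Then
$R/\mathfrak b=k[y]/y^e$, where $y=t^{e+1}$ lies in $\mathfrak bS$. So
$\ind_R(S)\geq e=\delta(R)$, and equality holds in Theorem~\ref{proper}.
\end{example}

\begin{example}[Dependence on the dimension]\label{dimension}
Let $R$ be regular local of dimension $d\geq1$, with $\m=(x_1,\dots,x_d)$. Let
$S=\prod_iR[\m/x_i]$, which is universally submersive over $R$. If $\ind_R(S)=n$,
then $R$ is a retract of an iterated extension of the complexes $S\lt I^{\otimes j}$
for $j<n$. These lie in degrees $\leq n-1$. The ideal $\m S$ is principal, so their
local cohomology at $\m$ lies in degrees $\leq n$. As $H^d_\m(R)\neq0$, we get
$n\geq d$.
\end{example}

\begin{example}[Failure over a normal non-noetherian domain]\label{nonnoeth}
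Let $R_0=\mathbb F_2[x,y,z]/(x^3+y^3+z^3)$ and $N=R_0/(x,y)$. The class $u=z^2$ is
nonzero in $N$. It vanishes in $N\otimes_{R_0}R_0^{1/2}$, because $z^4\in(x^2,y^2)$.
Let $R$ be the tensor product over $\mathbb F_2$ of countably many copies of $R_0$.
This is a normal domain, and $S=R^{1/2}$ is an integral extension of it.

Let $N_j$ be the $R$-module obtained by replacing the first $j$ tensor factors of $R$
by $N$. Define $N_j\to N_{j+1}$ by $1\mapsto u$ in the $(j+1)$st factor, and let
$N_\infty$ be the colimit. It is nonzero, since $u^{\otimes j}\neq0$ for all $j$. On
the other hand, the map $R_0^{1/2}\to N\lt_{R_0}R_0^{1/2}$ given by $u$ is zero. So
every transition map becomes zero after derived base change to $S$, and
$N_\infty\lt_RS=0$. Thus $R\to S$ is universally submersive, but \eqref{descent} is
not even conservative.
\end{example}

\end{document}
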